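\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\uE}{\underline E}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}
\title{Moving lemmas over ramified regular rings\\ and the Gersten conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two geometric theorems over a regular base which may be ramified. They give the Gersten conjecture for every regular semi-local ring in three cases: \'etale cohomology with locally constant coefficients of invertible order, $K$-theory with finite coefficients of invertible order, and Witt groups when $2$ is invertible. The Bloch--Ogus theorem follows for all regular schemes. We also obtain purity for quadratic spaces, and the Grothendieck--Serre conjecture for $SL_{1,D}$ when the degree of $D$ is invertible.
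\end{abstract}

\section{Introduction}
Panin \cite{Pa22} derives from a moving lemma the exactness of the Cousin complexes of \'etale cohomology, of $K$-theory with finite coefficients and of Witt groups. His rings are semi-local rings on certain smooth schemes over a d.v.r. Our main result, Theorem \ref{main}, removes the smoothness hypothesis: regularity is enough.

The equicharacteristic case is classical \cite{Qu,BO,CHK,Pa03,BGPW}. For smooth and unramified rings see also \cite{GL,Ja18,GiP,GT}. In the ramified case there are results for semi-stable schemes \cite{Lu}, for henselian rings \cite{Sa,Fe2}, and for Witt groups in dimension at most four \cite{BW}. Recently Tursunbaev \cite{Tu} proved the injectivity of $W(R)\to W(K)$, and Li \cite{Li} proved exactness at the first two terms for $K_2$. Chow groups of regular local rings are studied in \cite{Laz}, and we claim no novelty for that last term of the complexes. To our knowledge, exactness of the whole complex was open for each of the three theories. For $K$-theory the hypothesis on the coefficients cannot be dropped, by the counterexamples of Feld \cite{Fe1} and OpenAI \cite{OAI}.

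The proof runs as follows. A cohomology class of the Cousin complex is lifted to a regular alteration, where it becomes a Nisnevich cohomology class. After a further alteration this class extends to a \emph{smooth} scheme over the base, and vanishes on a fibrewise dense open subset (Theorem \ref{extension}). This is the main new step. Finally the alteration is moved into that open subset (Theorem \ref{moving}).

The idea of lowering fibre dimensions by cutting a blow-up with hypersurfaces is due to Tursunbaev \cite[Lemma 2.1]{Tu}, who develops a construction of Panin and Pimenov \cite{PP}. Theorem \ref{moving} refines it by keeping track of a homotopy inside a prescribed open set. The passage from \'etale cohomology to Witt groups is Jacobson's \cite{Ja17,Ja18}, and the passage to non-excellent local rings is Panin's \cite{Pa03}.

\section{Agreements}\label{agreements}
We use the following conventions.

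$R$ is a regular semi-local domain, $K$ is its fraction field, $X=\Spec R$, and $X^{(c)}$ is the set of points of codimension $c$. We call $R$ and $X$ \emph{arithmetic} if $R$ is a localization of a finitely generated $\Z$-algebra. \textbf{In Sections \ref{geom}, \ref{general} and \ref{pfmoving}--\ref{pfgeneral} the scheme $X$ is arithmetic and $\ell$ is a prime invertible on $X$.}

For a point $t$ of a finite type $X$-scheme, lying over $x$, put
$$\delta(t)=\operatorname{tr.deg}(k(t)/k(x))-\dim\cO_{X,x}.$$
Cycles are graded by $\delta$, so $X$ has $\delta$-dimension $0$. Dimensions of fibres have their usual meaning.

An \emph{alteration} is a projective, surjective, generically finite morphism of integral schemes. It is \emph{regular} if its source is regular. We write snc for strict normal crossings. If a finite group $G$ acts on a scheme, $G_t$ is the stabilizer of a point $t$ and $I_t\subset G_t$ is its inertia group.

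The following three theorems will be used. In (A) and (B) the scheme $X$ is arithmetic.
\begin{itemize}
\item[(A)] (Gabber \cite[Theorems 2.1, 2.4]{IT}, Temkin \cite[Theorem 1.2.5]{Te}.) Let $Y$ be an integral projective $X$-scheme, $Z\subsetneq Y$ a closed subset and $r$ an integer invertible on $X$. Then $Y$ has a regular alteration of degree prime to $r$ on which the preimage of $Z$ is an snc divisor.
\item[(B)] (Gabber \cite[Theorem 1.1]{IT}.) Let a finite group $G$ of invertible order act generically freely on a connected smooth projective $X$-scheme $P$, preserving a relative snc divisor $\mathcal D$. Let $P^\circ$ be the locus in $P-\mathcal D$ where the action is free. Then there are a smooth projective $X$-scheme $Q$ and a birational morphism $Q\to P/G$ such that the preimage of $P^\circ/G$ is dense in every fibre of $Q\to X$.

Precisely, the cited theorem gives a projective modification of $P/G$ which is log smooth over $X$, with trivial locus the preimage of $P^\circ/G$. A log blow-up \cite{Ni} makes it smooth.
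\item[(C)] (Popescu \cite{Po}.) Every regular local ring is a filtered colimit of arithmetic regular local rings.
\end{itemize}

\section{Geometric theorems}\label{geom}
A \emph{test scheme} is a projective local complete intersection $X$-scheme of pure $\delta$-dimension $0$. It need not be flat over $X$. Regular alterations of $X$ are test schemes.

An \emph{admissible triple} $(Q,U,Q^\circ)$ consists of a connected smooth projective $X$-scheme $Q$ and open subsets $Q^\circ\subset U\subset Q$, with $Q^\circ$ dense in every closed fibre of $Q\to X$.

Let $H_0(U)$ be the group of cycles of $\delta$-dimension $0$ on $U$ with support proper over $X$, modulo the relations $g_*[\cY_0]=g_*[\cY_1]$. Here $\cY$ is a proper $\Aff^1_X$-scheme of pure $\delta$-dimension $1$ whose fibres $\cY_0,\cY_1$ are Cartier divisors, and $g:\cY\to U$ is an $X$-morphism. These relations preserve the degree over $X$.

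\begin{thm}[A moving lemma]\label{moving}
Let $(Q,U,Q^\circ)$ be admissible, $Y$ a test scheme and $g:Y\to U$ an $X$-morphism. Then $g_*[Y]\in H_0(U)$ is an integral linear combination of classes $g_{i*}[Y_i]$, where $Y_i$ is finite and flat over $X$ and $g_i$ maps $Y_i$ to $Q^\circ$.
\end{thm}

The second theorem concerns sheaves that come from finite groups. Let $X_1\to X$ be a torsor under a finite group $\Gamma_0$. Let $N$ be a spectrum with $\Gamma_0$-action such that $\bigoplus_i\pi_iN$ is finite. It defines a locally constant \'etale sheaf of spectra. For an $X$-scheme $T$, a finite group $H$ mapping to $\Gamma_0$, and a finite $H$-set $S$, put
$$\Phi(T)=\pi_0R\Gamma_{et}(T,N),\qquad \Phi_H(S)=\pi_0(N^S)^{hH}.$$
Spectra are needed only for $K$-theory. The basic example is $\Phi(T)=H^m_{et}(T,F)$ and $\Phi_H(S)=H^m(H,F^S)$ for a finite $\Gamma_0$-module $F$.

An $H$-torsor $T'\to T$ with an equivariant $X$-morphism $T'\to X_1$ gives a map
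\begin{equation}\label{infl}
\Phi_H(S)\longrightarrow\Phi((T'\times S)/H),
\end{equation}
natural in all the data, including $H$. If $T$ is local henselian, the value of $\Phi$ on a finite \'etale $T$-scheme is the colimit of the left-hand sides over the finite quotients $H$ of the Galois group of the residue field.

The Nisnevich sheaf $\cM$ associated with such a $\Phi$ is called a \emph{Galois sheaf} if $\cM(\cO)\to\cM(\operatorname{Frac}\cO)$ is injective for all regular henselian local $\cO$. On a regular scheme, sections of a Galois sheaf are determined by their generic values.

\begin{thm}[Extension to a smooth scheme]\label{extension}
Let $Y_0\to X$ be a regular alteration, $\cM$ a Galois sheaf and $b\in H^j_{Nis}(Y_0,\cM)$, where $j>0$. Then there are a regular alteration $Y\to Y_0$ of degree prime to $\ell$, an admissible triple $(Q,U,Q^\circ)$, an $X$-morphism $g:Y\to U$ and a class $b_U\in H^j_{Nis}(U,\cM)$ such that
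$$g^*b_U=b|_Y\qquad\text{and}\qquad b_U|_{Q^\circ}=0.$$
\end{thm}

\section{A general result on Cousin complexes}\label{general}
We use Rost's cycle modules \cite{Ro}; see \cite{DFJ} for an excellent base. For a cycle module $E$ and a finite type $X$-scheme $T$, let $C(T)$ be the complex with terms $C_i(T)=\bigoplus_{\delta(t)=i}E_*(k(t))$, and let $A_i(T)$ be its homology. On a regular scheme we also index by codimension and write $C^j$, $A^j$.

We need proper push-forward, smooth pull-back, multiplication by units and boundary maps \cite[\S\S3, 4]{Ro}. We also need homotopy invariance for vector bundles, which reduces to the case of a field by filtering the base \cite[Proposition 8.6]{Ro}.

\begin{defn}\label{galois}
A \emph{Galois theory} over $X$ is a graded presheaf $E_*$ on $X$-schemes, killed by a power of $\ell$, commuting with filtered colimits of rings, and equipped with products $\cO(T)^\times\otimes E_m(T)\to E_{m+1}(T)$. It must satisfy the following conditions.
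\begin{itemize}
\item[(E1)] The values on fields form a cycle module with these products. If $V$ is a d.v.r.\ with uniformizer $\pi$ and $\alpha\in E_*(V)$, then $\partial(\alpha)=0$ and $\partial(\{\pi\}\alpha)$ is the restriction of $\alpha$ to the residue field.
\item[(E2)] The Nisnevich sheaf $\cE_m$ associated with $E_m$ is isomorphic to the one associated with some $\Phi$ as in Section \ref{geom}.
\item[(E3)] If $X'$ is an arithmetic regular semi-local $X$-scheme and $A^j(X')=0$ for all $j>0$, then $E_*(X')\to A^0(X')$ is bijective.
\end{itemize}
\end{defn}

By (E2), $E_*(\cO)=E_*(k)$ for a henselian local ring $\cO$ with residue field $k$. If $\cO$ is regular, applying (E1) along a regular system of parameters shows that $E_*(\cO)\to E_*(\operatorname{Frac}\cO)$ is injective. So each $\cE_m$ is a Galois sheaf.

\begin{thm}\label{cousin}
For a Galois theory $E$ over $X$, the complex
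$$0\to E_*(X)\to C^0(X)\to C^1(X)\to\cdots$$
is exact.
\end{thm}

\section{The Gersten conjecture for three theories}
The complexes below are rows of coniveau spectral sequences. Their terms are identified by absolute purity \cite{Fu} or by d\'evissage \cite{Qu,BW}.

\begin{thm}\label{main}
Let $R$ be any regular semi-local domain, and let $r$ be a positive integer invertible in $R$.

{\rm(a)} For every locally constant constructible sheaf $F$ of $\Z/r$-modules on $X$ and every $m$, the following complex is exact:
$$0\to H^m_{et}(R,F)\to H^m_{et}(K,F)\to\bigoplus_{x\in X^{(1)}}H^{m-1}_{et}(k(x),F(-1))\to\cdots$$

{\rm(b)} For every $m$, the following complex is exact:
$$0\to K_m(R;\Z/r)\to K_m(K;\Z/r)\to\bigoplus_{x\in X^{(1)}}K_{m-1}(k(x);\Z/r)\to\cdots$$

{\rm(c)} If $2\in R^\times$, the Gersten--Witt complex is exact:
$$0\to W(R)\to W(K)\to\bigoplus_{x\in X^{(1)}}W(k(x))\to\bigoplus_{x\in X^{(2)}}W(k(x))\to\cdots$$
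\end{thm}

\begin{cor}
Let $Y$ be a regular noetherian scheme of finite dimension on which $r$ is invertible, and let $F$ be a sheaf on $Y$ as in {\rm(a)}. Then the coniveau spectral sequence has the form
$$E_2^{p,q}=H^p_{Zar}(Y,\mathcal H^q(F))\Rightarrow H^{p+q}_{et}(Y,F).$$
If $Y$ is excellent, then $H^c_{Zar}(Y,\mathcal H^c(\mu_r^{\otimes c}))=CH^c(Y)/r$.
\end{cor}
\begin{proof}
By (a), the rows of the $E_1$-term come from flasque resolutions of the sheaves $\mathcal H^q(F)$. For $F=\mu_r^{\otimes c}$ and $q=c$, the last differential is the divisor map modulo $r$, up to sign \cite{JSS}.
\end{proof}

\begin{rem}
Feld \cite{Fe1} constructs a regular local ring of dimension two and residue characteristic $3$ for which $K_2(R;\Z/3)\to K_2(K;\Z/3)$ is not injective. So (b) fails in general if $r$ is not invertible. We prove nothing here about $K$-theory with rational coefficients.
\end{rem}

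\section{Purity for quadratic spaces}
\begin{cor}
Suppose $2\in R^\times$. A quadratic space $\psi$ over $K$ which extends to $R_{\mathfrak p}$ for every prime $\mathfrak p$ of height one extends to $R$.
\end{cor}
\begin{proof}[Reduction to Theorem \ref{main}]
We argue as in \cite{Pa22}. By (c) there is a space $\varphi$ over $R$ with $\varphi_K\cong\psi\perp\mathbb H^n$ for some $n\ge0$. A space over $R$ which is isotropic over $K$ is isotropic over $R$ \cite[Theorem 1.1]{Tu}. Hence $\varphi$ splits off a hyperbolic plane if $n>0$. Conclude by Witt cancellation over $K$ and induction on $n$.
\end{proof}

\section{The groups $SL_{1,D}$ over ramified rings}
For unramified rings the Grothendieck--Serre conjecture is now a theorem of Liu \cite{Liu}. The next result allows ramification. It does not cover algebras whose degree is divisible by the residue characteristic.

\begin{thm}
Let $R$ be a regular local ring and $D$ an Azumaya $R$-algebra whose degree $n$ is invertible in $R$. A unit $a\in R^\times$ which is a reduced norm of $D_K$ is a reduced norm of $D$.
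\end{thm}
\begin{proof}[Reduction to Theorem \ref{moving}]
The hypothesis reads $at^n=\Nrd(x)$ with $x\in D$ and $0\ne t\in R$. So by (C) we may assume that $R$ is arithmetic.

The scheme $T=\{\Nrd=a\}$ is a $\mu_n$-torsor over $PGL_1(D)$. The latter is the complement of a relative snc divisor in a smooth projective $X$-scheme, a twisted form of the scheme of complete collineations \cite{Va}. By Abhyankar's lemma the normalization of this scheme in $T$ is log smooth over $X$. A log blow-up gives an admissible triple $(Q,Q,T)$.

Apply (A) to the closure in $Q$ of a $K$-point of $T$. We get a test scheme $Y\to Q$ of degree $d$ prime to $n$. Theorem \ref{moving} gives finite free $R$-algebras $R_i$ of ranks $d_i$, with $T(R_i)\neq\emptyset$ and $d\in\sum d_i\Z$. The embedding $D\otimes R_i\subset M_{d_i}(D)$ shows that $a^{d_i}\in\Nrd(GL_{d_i}(D))$. This group is $\Nrd(D^\times)$, since $D$ is semi-local. Thus $a^d$ and $a^n=\Nrd(a)$ are reduced norms, and so is $a$.
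\end{proof}

\section{Proof of Theorem \ref{moving}}\label{pfmoving}
Let $\mathcal F\subset H_0(U)$ be the subgroup generated by the classes allowed in the theorem. We use induction on the largest dimension $e\geq 0$ of a closed fibre of $Y\to X$.

Using $g$ and a projective embedding, embed $Y$ in $P=Q\times_X\Pro^N_X$, with $c=\dim(P/X)\ge2$. This is a regular embedding of codimension $c$. Let $B$ be the blow-up of $P$ along $Y$ and let $\Theta$ be the exceptional divisor. Both are local complete intersections over $X$, hence Cohen--Macaulay. Choose an ample line bundle $H$ on $B$ which restricts to $\cO(1)$ on the fibres of the $\Pro^{c-1}$-bundle $\Theta\to Y$.

Let $B_\infty$ and $B_1$ be the preimages in $B$ of $Q-U$ and $Q-Q^\circ$. Note that $B_\infty\cap\Theta=\emptyset$. The closed fibres of $B$ have dimension at most $c-1+\max(e,1)$. Those of $B_\infty$ have dimension at most $c-1$. If $e=0$, the same bound $c-1$ holds for $B_1$.

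Fix a prime $q$. Every sufficiently high power of $H$ has a section which is non-zero at finitely many given points. Choose successively $c-1$ sections of powers $H^{q^{a}}$. Require each to be non-zero at the generic points of what remains of $B$, of $\Theta$, and of the closed fibres of $B$, $B_\infty$ and $B_1$. Their common zero scheme $C$ has these properties:
\begin{itemize}
\item $C$ is a local complete intersection over $X$ of pure $\delta$-dimension $1$, with closed fibres of dimension at most $\max(e,1)$;
\item $\Theta_C=\Theta\cap C$ is a Cartier divisor on $C$, and $[\Theta_C]$ pushes forward to $q^w[Y]$ for some $w$, by the projective bundle formula;
\item $C_\infty=C\cap B_\infty$ is finite over $X$, and so is $C\cap B_1$ if $e=0$.
\end{itemize}

Choose a finite set of closed points of $C$ meeting every irreducible component of $C$ and of its closed fibres. Include all closed points of $C_\infty$ and, if $e=0$, of $C\cap B_1$. Let $\theta$ be the canonical section of $\cO(\Theta_C)$; it is invertible on $C_\infty$. By Serre vanishing, for large $a$ there are sections
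$$\sigma_1\in H^0(C,H^a),\qquad\sigma_2\in H^0(C,H^a(\Theta_C))$$
which are non-zero at the chosen points and satisfy $\sigma_2=\sigma_1\theta$ on $C_\infty$.

The zero schemes $Y_1,Y_2$ of $\sigma_1,\sigma_2$ are test schemes mapping to $U$. If $e>0$, their closed fibres have dimension less than $e$, so their classes lie in $\mathcal F$ by induction. If $e=0$, they are finite over $X$ and map to $Q^\circ$. They are then flat, being Cohen--Macaulay of pure $\delta$-dimension $0$ over a regular base. So again their classes lie in $\mathcal F$.

The divisor $\cY=\{(1-t)\sigma_1\theta+t\sigma_2=0\}$ in $C\times\Aff^1$ misses $C_\infty\times\Aff^1$. Hence it maps to $U$, and gives the relation
$$[Y_2]=[Y_1]+q^wg_*[Y]$$
in $H_0(U)$. Thus $q^wg_*[Y]\in\mathcal F$. Taking $q=2$ and $q=3$ completes the proof. \qed

\section{Proof of Theorem \ref{extension}}\label{pfextension}
\subsection*{Step 1. Descent to a finite group}
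Nisnevich cohomology of the quasi-projective scheme $Y_0$ is computed by \v Cech cocycles \cite[Proposition 3.1.9]{MV}. So $b$ is represented by a cocycle $\alpha\in\cM(V^{j+1})$. Here $V\to Y_0$ is a separated Nisnevich cover of finite type, and powers are taken over $Y_0$.

Choose a finite Galois extension $L$ of the function field of $Y_0$, with group $\Gamma$, which contains $\mu_\ell$ and splits $V$ and $X_1$. Fix an $L$-point of $X_1$; it gives a homomorphism $\Gamma\to\Gamma_0$. Let $S$ be the finite $\Gamma$-set of $L$-points of $V$ over $Y_0$. After enlarging $L$, the generic value of $\alpha$ comes from an element $\tilde\alpha\in\Phi_\Gamma(S^{j+1})$ whose \v Cech coboundary is zero.

Let $Y'$ be the normalization of $Y_0$ in $L$. It maps equivariantly to $X_1$. Since $Y'$ is normal, $V\times_{Y_0}Y'=\coprod_{s\in S}Y'_s$ with $Y'_s\subset Y'$ open. For $y\in Y'$ put $S(y)=\{s: y\in Y'_s\}$.

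Consider triples $(I,H,S_0)$, where $H$ is a finite group mapping to $\Gamma$, $I$ is a normal subgroup of $H$, and $S_0\subset S$ is $H$-stable. Call such a triple \emph{good} if
\begin{itemize}
\item[(i)] $H$ fixes an element of $S_0$;
\item[(ii)] $I$ acts trivially on $S_0$ and has trivial image in $\Gamma_0$;
\item[(iii)] the image of $\tilde\alpha$ in $\Phi_H(S_0^{j+1})$ comes from $\Phi_{H/I}(S_0^{j+1})$.
\end{itemize}
If $(I,H,S_0)$ is good and $H'\to H$ maps a normal subgroup $I'$ into $I$, then $(I',H',S_0)$ is good. We call this \emph{inheritance}.

\emph{After enlarging $L$, the triple $(I_y,\Gamma_y,S(y))$ is good for every $y\in Y'$.}
Indeed, (i) holds because $V$ is a Nisnevich cover, and (ii) holds because $V$ and $X_1$ are \'etale. Let $y$ lie over $y_0\in Y_0$. The set $S(y)$ describes the finite \'etale part $V^f$ of $V$ over the henselization at $y_0$. The restriction of $\alpha$ to $(V^f)^{j+1}$ comes from a finite quotient of the Galois group of $k(y_0)$. So (iii) holds at all points over $y_0$ once $L$ is large enough.

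For $y'$ in a dense open subset of the closure of $y$, we have $I_{y'}=I_y$, $S(y')=S(y)$ and $\Gamma_{y'}\subset\Gamma_y$. Thus goodness spreads to a dense open subset of the closure of $y_0$. By inheritance it persists when $L$ grows. Noetherian induction on $Y_0$ proves the claim.

\subsection*{Step 2. Strata}
Let $\Sigma$ be the smallest set of irreducible closed subsets of $Y'$ which contains $Y'$, the components of the fixed loci of elements of $\Gamma$, and the components of the sets $Y'-Y'_s$, and which is closed under taking components of intersections. It is finite and $\Gamma$-stable.

Each $y\in Y'$ lies in a smallest member $\sigma(y)$ of $\Sigma$. Write $(I_\sigma,\Gamma_\sigma,S_\sigma)$ for the good triple at the generic point of $\sigma$. Then $\Gamma_\sigma$ is the stabilizer of $\sigma$, and $S(y)=S_{\sigma(y)}$. If $\sigma\subset\tau$, then $I_\tau\subset I_\sigma$ and $S_\sigma\subset S_\tau$.

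Let $\Gamma_\ell$ be a Sylow $\ell$-subgroup of $\Gamma$. Blow up $Y'$ along the product of the ideals of all $\sigma\neq Y'$, and take the quotient by $\Gamma_\ell$. Apply (A) to the quotient and to the image of the union of the preimages of these $\sigma$. We obtain a regular alteration $Y_1\to Y_0$ of degree prime to $\ell$, with function field $K_1$ and an snc divisor $D=\bigcup D_k$.

The algebra $L_1=L\otimes_{L^{\Gamma_\ell}}K_1$ is a field with Galois group $\Gamma_\ell$ over $K_1$. Let $Y_1'$ be the normalization of $Y_1$ in $L_1$. It is \'etale over $Y_1-D$ and maps equivariantly to the blow-up of $Y'$. For a point of $Y_1'$, we write $\sigma(y)$ for the value of $\sigma$ at its image in $Y'$.

Let $(D'_i)_{i\in J}$ be the prime divisors of $Y'_1$ over $D$. Let $\sigma_i$ be the value of $\sigma$ at the generic point of $D_i'$, and put $J(y)=\{i:y\in D'_i\}$. The preimage in $Y_1'$ of any $\sigma\ne Y'$ is a union of some $D'_i$. Consequently
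\begin{equation}\label{smallest}
\sigma(y)\text{ is the smallest of the sets }Y'\text{ and }\sigma_i,\quad i\in J(y).
\end{equation}

\subsection*{Step 3. Inertia is detected by line bundles}
Put $e=|\Gamma_\ell|$. Cover $Y_1$ by finitely many open sets on which every $D_k$ is principal. Adjoin to $L_1$ all $e$-th roots of the chosen equations. Since $\mu_\ell\subset K_1$, the Galois group $G$ of the resulting field over $K_1$ is an $\ell$-group. It maps onto $\Gamma_\ell$. Let $Y''$ be the normalization of $Y_1$ in this field, so that $Y''/G=Y_1$. We pull back the functions $\sigma(-)$ and $J(-)$ to $Y''$.

Let $y\in Y''$. Let $\cO\subset\cO'\subset\cO''$ be the strict henselizations of $Y_1,Y_1',Y''$ at a geometric point over $y$. Let $t_1,\dots,t_c$ be chosen equations of the components of $D$ through its image. Abhyankar's lemma gives
$$\cO\subset\cO'\subset\cO^\sharp=\cO[t_1^{1/e},\dots,t_c^{1/e}]\subset\cO''.$$
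The ring $\cO^\sharp$ is regular and has exactly one prime divisor over each $t_k$. So $J(y)=\{i_1,\dots,i_c\}$, with exactly one $i_k$ over each $t_k$. We draw three conclusions.
\begin{itemize}
\item[(1)] Call a subset of $J$ \emph{occurring} if it equals some $J(y)$. Every subset of an occurring set is occurring: use the primes of $\cO^\sharp$ generated by some of the $t_k^{1/e}$.
\item[(2)] The functions $t_k^{1/e}$ define Cartier divisors $D''_i$ on $Y''$, supported on the preimages of the $D'_i$. They are permuted by $G$.
\item[(3)] An element $\gamma\in I_y\subset G$ fixes each $i\in J(y)$. Let $J(y,\gamma)$ be the set of those $i\in J(y)$ for which $\gamma$ acts non-trivially on the fibre of $\cO(D''_i)$ at $y$. Then the image of $\gamma$ in $\Gamma$ lies in the subgroup generated by the $I_{\sigma_i}$, $i\in J(y,\gamma)$.
\end{itemize}
To see (3), note that $\gamma$ acts on $\cO^\sharp$ through an element $(\chi_1,\dots,\chi_c)\in\mu_e^c$. We have $\chi_k\ne1$ exactly when $i_k\in J(y,\gamma)$. The $k$-th factor of $\mu_e^c$ acts trivially modulo $t_k^{1/e}$. So it maps to the inertia group of $D'_{i_k}$, which is contained in $I_{\sigma_{i_k}}$.

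\subsection*{Step 4. The ambient scheme}
Choose a line bundle $H$ on $Y''$, pulled back from $Y_1$, such that $H$ is very ample and all $H(D''_i)$ are globally generated. Choose a finite $G$-stable family of sections of $H$ defining an equivariant embedding $Y''\subset\Pro^n_X$. Choose finite families of generating sections of the $H(D''_i)$, indexed by sets $B_i$, whose union is $G$-stable.

Let $P_i\to\Pro^n_X$ be the bundle of lines in $\cO\oplus\cO(1)^{B_i}$. Let $\mathcal L_i$ be the dual of its tautological line bundle and $s_i\in H^0(\mathcal L_i)$ the first coordinate. The subbundle $\cO(-D''_i)\subset\cO\oplus H^{B_i}$ lifts $Y''$ to $P_i$.

Form the fibre product of all $P_i$ over $\Pro^n_X$, and multiply it by $X_1$ over $X$. Let $P$ be the connected component containing $Y''$. It is smooth and projective over $X$, and $Y''\subset P$ is $G$-equivariant. The pair $(\mathcal L_i,s_i)$ restricts to $\cO(D_i'')$ with its canonical section. The divisor $\mathcal D=\bigcup\{s_i=0\}$ is a $G$-stable relative snc divisor. Let $P^\circ$ be as in (B). It contains the generic point of $Y''$.

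For $z\in P$ put $J(z)=\{i:s_i(z)=0\}$. When $J(z)$ is occurring, define $\sigma(z)$ by \eqref{smallest}. Let $\Omega'$ be the interior of the set
$$\{z\in P:\ J(z)\text{ is occurring, and }I_z\text{ maps into }I_{\sigma(z)}\}.$$
It is $G$-stable and contains $P^\circ$.

\emph{The set $\Omega'$ contains $Y''$.} Let $y\in Y''$. Remove from $P$ the divisors $\{s_i=0\}$ not containing $y$. For each $\gamma\in G$, remove also the connected components of its fixed locus not containing $y$. Let $z$ be a remaining point. Then $J(z)\subset J(y)$ is occurring, by (1).

If $\gamma\in I_z$, then $y$ and $z$ lie in one connected component of the fixed locus of $\gamma$. For $i\in J(y,\gamma)$, the element $\gamma$ acts on $\mathcal L_i$ along this component by a non-trivial root of unity of $\ell$-power order. Since $s_i$ is $\gamma$-invariant, it vanishes there. Thus $J(y,\gamma)\subset J(z)$. By (3) and \eqref{smallest}, $\gamma$ maps into $I_{\sigma(z)}$. The claim follows.

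For $z\in\Omega'$ the group $G_z$ preserves $J(z)$, so it maps into $\Gamma_{\sigma(z)}$. By inheritance,
\begin{equation}\label{good}
(I_z,G_z,S_{\sigma(z)})\text{ is good for every }z\in\Omega'.
\end{equation}

Put $\Omega=\Omega'/G$. Choose $Q\to P/G$ as in (B), and let $U$ and $Q^\circ$ be the preimages of $\Omega$ and $P^\circ/G$. The triple $(Q,U,Q^\circ)$ is admissible.

\subsection*{Step 5. Extension of the cocycle}
By \eqref{smallest}, $S_{\sigma(z)}$ is the intersection of the sets $S_{\sigma_i}$, $i\in J(z)$. Hence
$$\{(z,s)\in\Omega'\times S:\ s\in S_{\sigma(z)}\}$$
is open in $\Omega'\times S$. Let $V_\Omega$ be its quotient by $G$.

Let $z\in\Omega'$ lie over $u\in\Omega$. The ring $(\cO^h_z)^{I_z}$ is a $G_z/I_z$-torsor over $\cO^h_u$ \cite[Chapter X]{Ra}. By \eqref{good}(ii), the part of $V_\Omega$ which is finite over $\cO^h_u$ is the \'etale cover associated with this torsor and the set $S_{\sigma(z)}$. It contains all points of $V_\Omega$ over $u$, and it has a section by \eqref{good}(i). So $V_\Omega\to\Omega$ is a Nisnevich cover. Let $V_U$ be its pull-back to $U$.

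Over $Q^\circ$ we have the $G$-torsor pulled back from $P^\circ$, and $V_U$ is the cover associated with $S$. By \eqref{infl}, $\tilde\alpha$ defines a section $\alpha_U$ of $\cM$ on the part of $V_U^{j+1}$ over $Q^\circ$.

Let a point of $V_U^{j+1}$ lie over $u$. Apply \eqref{good}(iii) and \eqref{infl} to the $G_z/I_z$-torsor above. We get a section of $\cM$ over the henselization at this point, with the same generic value as $\alpha_U$. Since $V_U^{j+1}$ is regular and $\cM$ is a Galois sheaf, these local extensions are unique, and they glue. Thus $\alpha_U\in\cM(V_U^{j+1})$. It is a cocycle, because it is one generically.

Let $b_U$ be its class. The generic triple is good, so $S$ has a $\Gamma$-fixed element. Hence $V_U$ has a section over $Q^\circ$, and $b_U|_{Q^\circ}=0$ because $j>0$.

\subsection*{Step 6. Restriction to an alteration}
The inclusion $Y''\subset\Omega'$ gives a morphism $Y_1\to\Omega$. It sends the generic point into the regular scheme $P^\circ/G$. Since $Q\to P/G$ is proper and birational, this $K_1$-point lifts to $Q$, by the Lang--Nishimura lemma. Apply (A) to the closure of the lift in $Y_1\times_{P/G}Q$. We get a regular alteration $Y\to Y_1$ of degree prime to $\ell$, and a morphism $g:Y\to U$ over $\Omega$.

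The \'etale $Y_1$-schemes $V_\Omega\times_\Omega Y_1$ and $V\times_{Y_0}Y_1$ have the same $G$-equivariant pull-back to $Y''$, namely $\{(y,s):s\in S_{\sigma(y)}\}$. So they are isomorphic. At the generic point of $Y$, both $g^*\alpha_U$ and $\alpha|_Y$ are obtained from $\tilde\alpha$ and the $G$-torsor given by the generic point of $Y''$. As $Y$ is regular, the two cocycles coincide. Hence $g^*b_U=b|_Y$. \qed

\section{Proof of Theorem \ref{cousin}}\label{pfgeneral}
We use induction on $\dim X$. So we may assume the theorem for arithmetic regular local $X$-schemes of smaller dimension and, by continuity, for their henselizations. By (E3) it suffices to prove that $A^j(X)=0$ for $j>0$.

Let $T$ be of finite type over $X$. The terms of $C(T)$ are acyclic sheaves on the small Nisnevich site of $T$, being sums of direct images from points. Let $z$ be a cycle of $\delta$-dimension $i$ on $T$. By (E1), $\alpha\mapsto\alpha\cdot z$ maps $\cE_m$ to the closed elements of $C_i$. This gives a product
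$$H^j_{Nis}(T,\cE_m)\to A_{i-j}(T),\qquad b\mapsto b\cap z.$$
For a proper morphism $h$ one has $h_*(h^*b\cap z)=b\cap h_*z$, since this identity holds for the maps of complexes of sheaves.

\begin{lem}\label{pairing}
Let $(Q,U,Q^\circ)$ be admissible and $b\in H^j_{Nis}(U,\cE_m)$. For a cycle $z$ on $U$ of $\delta$-dimension $0$ with support $T$ proper over $X$, let $\langle b,z\rangle\in A^j(X)$ be the push-forward of $b|_T\cap z$. Then $\langle b,z\rangle$ depends only on the class of $z$ in $H_0(U)$.
\end{lem}
\begin{proof}
Let $\cY$ define a relation, and let $\tau$ be the coordinate on $\Aff^1$. For $t=0,1$, consider the specialization $\xi\mapsto\partial_{\tau=t}(\{\tau-t\}\xi)$. It is a map of complexes of sheaves, and it commutes with proper push-forward. By (E1) it sends $\alpha\cdot[\cY]$ to $\alpha\cdot[\cY_t]$.

So the two pairings are the specializations of one class in $A^j(\Aff^1_X)$, the push-forward of $g^*b\cap[\cY]$. This class is pulled back from $X$, so its specializations agree.
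\end{proof}

\begin{lem}\label{lift}
Let $f:Y\to X$ be a regular alteration of degree $d$, and let $Z\subset X$ be closed of pure codimension $j$. Then the image of $f_*:A_{-j}(f^{-1}Z)\to A_{-j}(Z)$ contains $d\cdot A_{-j}(Z)$.
\end{lem}
\begin{proof}
Choose an embedding $i:Y\to P=\Pro^N_X$. It is regular of codimension $N$; let $\mathcal N$ be its normal bundle. Restrict the deformation to the normal bundle over $Z$. Let $f^!$ be the composite
$$A_{-j}(Z)\to A_{N+1-j}(P_Z\times\mathbf G_m)\xrightarrow{\partial\circ\{\tau\}}A_{N-j}(\mathcal N_Z)\cong A_{-j}(f^{-1}Z),$$
where $\tau$ is the coordinate on $\mathbf G_m$. We show that $f_*f^!=\pm d$.

The group $A_{-j}(Z)$ embeds in the sum of the $E_*(k(z))$ over the generic points $z$ of $Z$. All our maps commute with localization on $X$. So we may assume that $X$ is local with closed point $z$, and $Z=z$.

For $\alpha\in E_*(k(z))$, the map $\xi\mapsto\xi\cdot\alpha$ is a morphism from Milnor $K$-theory to $E$ of cycle modules over $k(z)$. So $f_*f^!$ is, up to sign, multiplication by the degree of the refined Gysin class $i^![P_z]\in CH_0(Y_z)$. The embedding $\iota:z\to X$ is regular. By \cite[Theorems 6.2, 6.4 and \S20.1]{Ful},
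$$f_*i^![P_z]=f_*i^!\iota^![P]=f_*\iota^![Y]=\iota^!f_*[Y]=d[z].\qedhere$$
\end{proof}

\begin{lem}\label{snc}
Let $Y\to X$ be a regular alteration and $D\subset Y$ an snc divisor. For $j>0$, every element in the image of $A_{-j}(D)\to A^j(Y)$ has the form $b\cap[Y]$ with $b\in H^j_{Nis}(Y,\cE_*)$.
\end{lem}
\begin{proof}
Let $C^\bullet_D\subset C^\bullet(Y)$ be the subcomplex of Nisnevich sheaves supported on $D$. Let $\mathcal L\subset C^0(Y)$ be the subsheaf generated by the products $\{u_1,\dots,u_a\}\alpha$, where $a\ge0$, $\alpha$ is a section of $\cE_*$, and the $u_i$ are invertible outside $D$. We claim that
\begin{equation}\label{res}
0\to\cE_*\to\mathcal L\to C^1_D\to C^2_D\to\cdots
\end{equation}
is exact. This proves the lemma. Indeed, a global $j$-cocycle of $C_D^\bullet$ then defines a class $b\in H^j_{Nis}(Y,\cE_*)$, and $b\cap[Y]$ is its class in $A^j(Y)$.

First let $\cO'$ be the henselization of an arithmetic regular local $X$-scheme of dimension less than $\dim X$. Let $t_1,\dots,t_c$ be part of a regular system of parameters. Write $\{t_J\}$ for the symbol of the $t_k$, $k\in J$. Then
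\begin{equation}\label{symbols}
A^0(\cO'[1/t_1\cdots t_c])=\bigoplus_{J\subset\{1,\dots,c\}}\{t_J\}E_*(\cO'),
\end{equation}
where each summand is a copy of $E_*(\cO')$, and the higher $A^j$ vanish. For $c=0$ this is the induction hypothesis. The general case follows by induction on $c$, from the localization sequence for $t_c=0$ and the equality $E_*(\cO')=E_*(\cO'/t_c)$.

Now take the stalk of \eqref{res} at a henselian local ring $\cO$, in which $D$ has equation $t_1\cdots t_c$. We have $\dim\cO\le\dim X$. The stalk of $\mathcal L$ is $\sum_J\{t_J\}E_*(\cO)$.

Filter $D$ by the closed subsets $\{t_k\cdots t_c=0\}$. The successive differences are the spectra of $(\cO/t_k)[1/t_{k+1}\cdots t_c]$, and \eqref{symbols} applies to them. Hence $C_D^\bullet$ has cohomology only in degree $1$. This cohomology has a filtration with quotients $\bigoplus_{J'\subset\{k+1,\dots,c\}}\{t_{J'}\}E_*(\cO)$.

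If $k=\min J$, the boundary of $\{t_J\}\alpha$ is supported on $\{t_k\cdots t_c=0\}$. Its image in the $k$-th quotient is $\{t_{J-\{k\}}\}\alpha$. So the boundary maps $\bigoplus_{J\ne\emptyset}\{t_J\}E_*(\cO)$ bijectively onto $H^1(C_D^\bullet)$. This proves that \eqref{res} is exact.
\end{proof}

\begin{proof}[Reducing Theorem \ref{cousin} to Theorems \ref{moving} and \ref{extension}]
Let $a\in A^j(X)$ be homogeneous, with $j>0$. It comes from $A_{-j}(Z)$ for some closed $Z$ of pure codimension $j$. By (A) there is a regular alteration $f:Y_0\to X$ of degree $d$ prime to $\ell$ such that $f^{-1}Z$ is an snc divisor. Lemmas \ref{lift} and \ref{snc} give
$$da=f_*(b\cap[Y_0]),\qquad b\in H^j_{Nis}(Y_0,\cE_m).$$

Take $Y$, $g$ and $b_U$ from Theorem \ref{extension}, and let $d'$ be the degree of $Y\to Y_0$. By the projection formula,
$$d'da=\langle b_U,g_*[Y]\rangle.$$
By Theorem \ref{moving} and Lemma \ref{pairing}, the right-hand side is a combination of pairings with cycles supported in $Q^\circ$. These vanish, because $b_U|_{Q^\circ}=0$. Since $d'd$ is prime to $\ell$, we get $a=0$.
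\end{proof}

\section{Proof of Theorem \ref{main}}
\subsection*{Step 1. Arithmetic rings}
For (a) and (b) we may assume that $r$ is a power of a prime $\ell$. We check the conditions of Definition \ref{galois}. In both cases (E3) follows from the coniveau spectral sequence.

\emph{Part (a).} The twists $F(s)$ are periodic in $s$. Replacing $F$ by their sum over a period, we may assume $F\cong F(1)$. Then $E_m=H^m_{et}(-,F)$ satisfies (E1) and (E2). The differentials of its Rost complex and of its Cousin complex agree up to sign \cite{JSS}. So Theorem \ref{cousin} applies.

\emph{Part (b).} Take $E_m=K_m(-;\Z/r)$, using connective $K$-theory. Condition (E1) is standard \cite{Qu,Ro}. It remains to check (E2).

Let $\mathcal K$ be the \'etale sheaf of spectra associated with $K/r$. By the rigidity theorems of Suslin and Gabber \cite{Su,Ga}, it is pulled back from $\Spec\Z[1/\ell]$. Its homotopy sheaves are $\mu_r^{\otimes i}$ in degree $2i\geq 0$, and zero in other degrees.

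The \'etale cohomology of $\Z[1/\ell]$ with finite locally constant $\ell$-primary coefficients equals the cohomology of its fundamental group \cite[II, Proposition 2.9]{Mi}. So the finitely many Postnikov invariants of $\tau_{\le2m}\mathcal K$ descend, one after another, to a finite quotient $\Gamma_0$ of this group. Hence $\Phi(T)=\pi_mR\Gamma_{et}(T,\tau_{\le2m}\mathcal K)$ is of the kind considered in Section \ref{geom}.

We claim that $K_m(T;\Z/r)\to\Phi(T)$ is bijective for henselian local $T$. By rigidity we may take $T=\Spec k$ for a field $k$. Let $\mathrm{Fil}^i$ be the motivic filtration on $K(k)/r$ \cite{Le}. The spectrum $\mathrm{Fil}^i$ is $i$-connective, its \'etale sheafification is $\tau_{\geq 2i}\mathcal K$, and the $i$-th graded piece is $R\Gamma_{mot}(k,\Z/r(i))[2i]$. By the Beilinson--Lichtenbaum theorem \cite{Vo}, the cofibre of the map from this piece to $R\Gamma_{et}(k,\mu_r^{\otimes i})[2i]$ has homotopy only in degrees less than $i$. Therefore both maps
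$$K(k)/r\longrightarrow (K(k)/r)/\mathrm{Fil}^{m+1}\longrightarrow R\Gamma_{et}(k,\tau_{\le2m}\mathcal K)$$
are bijective on $\pi_m$. This proves (E2), and Theorem \ref{cousin} applies.

\emph{Part (c).} We follow Jacobson. The Gersten--Witt complex is filtered by subcomplexes $C(I^m)$ with terms $\bigoplus_{x\in X^{(j)}}I^{m-j}(k(x))$ \cite{Gi}. By the Milnor conjecture \cite{OVV}, $C(I^m)/C(I^{m+1})$ is the Cousin complex of $H^m_{et}(-,\Z/2)$. So by (a), the map $H^j(C(I^{m+1}))\to H^j(C(I^m))$ is surjective for $j>0$.

The residue fields of $X$ have bounded virtual $2$-cohomological dimension. So for large $m$ the signature identifies $C(I^m)$ with the Cousin complex of the real spectrum of $R$ with coefficients $\Z$ \cite{Ja17,Ja18}. As $R$ is regular and excellent, this complex computes the cohomology of the real spectrum \cite[Theorem 2.1]{Sc95}. As $R$ is semi-local, that cohomology vanishes in positive degrees \cite[\S19]{Sc94}.

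Hence the Gersten--Witt complex has no cohomology in positive degrees. The spectral sequence of \cite{BW} then identifies its $H^0$ with $W(R)$.

\subsection*{Step 2. Arbitrary local rings}
From now on $E_m$ denotes any of the three theories. The index is ignored for Witt groups, and Tate twists are suppressed. Let $\uE_m$ be the associated Zariski sheaf, and let $C$ denote the Cousin complex. All cohomology below is Zariski cohomology.

We use Panin's argument \cite{Pa03} and induction on $\dim R>0$. Write $R=\varinjlim R_\alpha$ as in (C), with $R_\alpha\to R$ local and with the coefficients defined over $R_\alpha$. Choose $f\in\mathfrak m-\mathfrak m^2$. For large $\alpha$ it comes from a regular parameter of $R_\alpha$.

Apply Step 1 to $R_\alpha$ and $R_\alpha/f$. The localization sequences show that $C(R_\alpha[1/f])$ is a resolution of $E_m(R_\alpha[1/f])$, and that
$$0\to E_m(R_\alpha)\to E_m(R_\alpha[1/f])\to E_{m-1}(R_\alpha/f)\to0$$
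is exact. The same sequence is then exact for $R$.

The Cousin complex is a flasque resolution of $\uE_m$ on $\Spec R_\alpha[1/f]$, by Step 1. The same holds on $\Spec R[1/f]$, by induction. Zariski cohomology of $\uE_m$ commutes with the limit. Hence $C(R[1/f])$ is a resolution of $E_m(R[1/f])$. By induction $C(R/f)$ is a resolution of $E_{m-1}(R/f)$. The exact sequence
$$0\to C(R/f)[-1]\to C(R)\to C(R[1/f])\to0$$
now proves the theorem for $R$.

\subsection*{Step 3. Arbitrary semi-local rings}
By Step 2 the Cousin complex is a flasque resolution of $\uE_m$ on every regular scheme under consideration. So it suffices to prove $H^j(X,\uE_m)=0$ for $j>0$. The coniveau spectral sequence then gives the remaining assertion in degree $0$.

The resolution has a further consequence. Suppose $u_1,\dots,u_c$ cut out a regular subscheme $Z$ of codimension $c$ in a regular scheme $Y$. Then
\begin{equation}\label{purity}
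H^j_Z(Y,\uE_m)\cong H^{j-c}(Z,\uE_{m-c}).
\end{equation}
This is a composite of isomorphisms for divisors, each induced by the residue map of $E$. So it commutes with transversal pull-backs. Recall also that $H^*(\Aff^s_k,\uE_m)=H^*(\Spec k,\uE_m)$ for a field $k$. This is \cite[Proposition 8.6]{Ro}; for Witt groups it follows in the same way from Milnor's exact sequence for $W(k(t))$.

\begin{lem}\label{rigid}
Let $P$ be a noetherian scheme of finite dimension, $Z\subset P$ a closed subscheme, and $i:Y\to Y'$ a morphism of regular $P$-schemes. Suppose that $Y\times_PZ=Z$ and $Y'\times_PZ=\Aff^s_Z$. Suppose that for each $z\in Z$ there are elements of $\cO_{P,z}$ which form a regular system of parameters of $\cO_{Y,z}$ and which, along $\Aff^s_z$, form a regular sequence cutting out $\Aff^s_z$ in $Y'$. Then
$$i^*:H^*_{\Aff^s_Z}(Y',\uE_m)\to H^*_Z(Y,\uE_m)$$
is bijective.
\end{lem}
\begin{proof}
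Filter the supports by codimension in $Z$. This reduces the claim to the case where $P$ is local and $Z$ is its closed point $z$. By \eqref{purity} the map becomes the restriction from $\Aff^s_z$ to a rational point, which is bijective.
\end{proof}

Taking $P=Y$ and $Y'=\Aff^1_Y$ shows that cohomology with supports is homotopy invariant.

We use induction on the number of closed points of $X$, and assume there are at least two. Let $b\in H^j(X,\uE_m)$ with $j>0$, and fix a closed point $x$. Put $R_x=\cO_{X,x}$. By induction $b$ vanishes on $\Spec R[1/a]$ for some $a$ which is non-zero at the other closed points. We may assume $a(x)=0$. Then $R/a^2=R_x/a^2$, and $b$ comes from a class
$$b'\in H^j_{a=0}(X,\uE_m)=H^j_{a=0}(\Spec R_x,\uE_m).$$

Choose a smooth $\Z[T]$-algebra $\Lambda$ and a map $\Lambda\to R$ with $T\mapsto a$, such that the theory $E$ is defined over $\Lambda$. In case (a) this is possible because a $\Gamma_0$-torsor over a semi-local ring is pulled back from $GL_n\to GL_n/\Gamma_0$.

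By (C), the class $b'$ is the pull-back of a class $c\in H^j_{T=0}(Y,\uE_m)$ along a $\Lambda$-morphism $\varphi:\Spec R_x\to Y$. Here $Y$ is regular, affine and of finite type over $\Lambda$. After shrinking, $Y$ is a regular subscheme $\{h_1=\dots=h_s=0\}$ of codimension $s$ in a principal open set $P_g$ of an affine space $P=\Aff^l_\Lambda$.

We use an auxiliary scheme borrowed from \cite{Po} and \cite[Lemma 5.3]{Tu}:
$$Y'=\{h_i=T^2\Delta_i,\ 1\le i\le s\}\subset(P_g\cup P_T)\times\Aff^s.$$
Where $T\ne0$ it is isomorphic to $P_T$. Over a point $z$ of $Z=Y\cap\{T=0\}$, its equations are congruent to the $h_i$ modulo $\mathfrak m_z^2$. So $Y'$ is regular. Its divisor $\{T=0\}$ is $\Aff^s_Z$, and $\Delta=0$ embeds $Y$ in $Y'$.

Let $u_1,\dots,u_n\in\cO_{P,z}$ lift a regular system of parameters of $\cO_{Y,z}$. Then $T\in(u,h)$. As $h_i=T^2\Delta_i$ on $Y'$, both $T$ and the $h_i$ lie in $(u)$ along $\Aff^s_z$. So the $u_i$ cut out $\Aff^s_z$, which has codimension $n$ in $Y'$. By Lemma \ref{rigid}, $c$ extends to a class $c'\in H^j_{T=0}(Y',\uE_m)$.

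Let $v\in R_x^l$ be the coordinates of $\varphi$. Choose $w\in R^l$ with $w\equiv v$ modulo $a^2$. Then $h_i(w)\in a^2R$, and $g(w)$ is a unit modulo $a$. So $w$ and $\Delta_i=h_i(w)/a^2$ define a $\Lambda$-morphism $\psi:X\to Y'$.

The same formulas with $v+t(w-v)$ in place of $w$ define a $\Lambda$-morphism $\Spec R_x\times\Aff^1\to Y'$. It joins $\varphi$ to the restriction of $\psi$. By homotopy invariance $\psi^*c'=b'$. So $b$ is the pull-back of a class in $H^j(Y',\uE_m)$.

Finally, $\psi$ factors through the semi-localization of a component of $Y'$ at finitely many points. That scheme is arithmetic, so its $H^j$ vanishes by Step 1. Hence $b=0$, and Theorem \ref{main} is proved. \qed

\end{document}
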